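\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Q{\mathcal{Q}}
\def\e{\varepsilon}
\renewcommand\d{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Continuity and singular sets for nonlinear parabolic equations]{Continuity and singular sets for degenerate and singular nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bounded weak solutions to the filtration equation with measurable coefficients and an arbitrary continuous nondecreasing nonlinearity $G$. We determine all the $G$ for which $G(u)$ must be continuous. The only obstruction is a pair of levels, one allowing extinction in finite time and the other finite speed of propagation. For every $G$ the discontinuities form a set of zero $(N-2)$-dimensional parabolic Hausdorff measure, and this exponent is optimal. Dirichlet data are always attained continuously.
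\end{abstract}

\maketitle

\section{Introduction}

This paper is about the continuity of bounded solutions to
\begin{equation}\label{eq}
\rho\,\d_t u=\Div \mathbf A\big(x,t,u,\nabla[G(u)]\big)\quad\text{in } Q_T:=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^N$, $N\ge1$, is a bounded open set with boundary $\mathcal S$. The model case is the filtration equation
\begin{equation}\label{model}
\rho\,\d_tu=\Delta[G(u)].
\end{equation}
Our standing hypotheses, in which $\Lambda\ge2$ is a constant, are the following.

\smallskip
{\bf H1.} $\rho=\rho(x)$ is measurable and $\Lambda^{-1}\le\rho\le\Lambda$.

\smallskip
{\bf H2.} $G:\R\to\R$ is continuous and nondecreasing.

\smallskip
{\bf H3.} $\mathbf A=\mathbf A(x,t,u,\xi)$ is a Borel function and $|\xi|^2+|\mathbf A|^2\le\Lambda\,\mathbf A\cdot\xi$.

\smallskip
\noindent Hypothesis {\bf H3} is uniform ellipticity. Our interior results are local, so they apply to any positive $\rho\in C(\Omega)$, whatever its behavior at $\mathcal S$.

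The equation is {\it degenerate} at the levels where $G$ has zero slope, and {\it singular} at those where $G$ has infinite slope. Under {\bf H2} both kinds of levels may be dense. The porous medium and fast diffusion equations are included. So are Stefan problems with any number of phases, in which $u$ is the enthalpy and $G(u)$ is the temperature. If $G$ is strictly increasing, continuity of $G(u)$ is the same as continuity of $u$.

\smallskip
Punzo and Strani \cite{PS} solved the Dirichlet problem for \eqref{model} in the class of continuous functions, for densities which may vanish or blow up at $\mathcal S$. Their $G$ is of class $C^1$ and may degenerate only at the origin. Restrictions of this type are common, because the classical continuity theorems of Caffarelli and Evans \cite{CE}, DiBenedetto \cite{DB1,DB2}, Sacks \cite{S} and Ziemer \cite{Z} concern a single exceptional level. Two such levels arise in the flow of immiscible fluids \cite{AD}.

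DiBenedetto and Vespri \cite{DV} treated all coercive graphs $G^{-1}$, that is, all Lipschitz $G$. Their theorem covers general operators if $N=2$, but only the Laplacian if $N\ge3$; see also \cite{GSV}. For measurable coefficients, graphs with finitely many jumps were handled by Gianazza and Vespri \cite{GV} and by Gianazza and Liao \cite{GL}. The latter authors name continuity for a general graph as the ultimate goal of the theory. If $G$ itself has a jump, the equation is elliptic-parabolic and continuity can fail \cite{DG}. For the logarithmic diffusion equation, the size of the discontinuity set was studied by Liao \cite{L}.

\smallskip
Two questions are therefore natural. For which $G$ is $G(u)$ always continuous? For the remaining $G$, how large can the set of discontinuities be? We answer both. Some condition on $G$ is needed even for \eqref{model}: in $\R^3$ the function
\begin{equation}\label{example}
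u=\min\{1,\,t^2/|x|^4\}\quad(t<0),\qquad u=0\quad(t\ge0),
\end{equation}
is a bounded weak solution to $\d_tu=\Delta(2u^{1/4}-u^{1/2})$, and it is discontinuous at the origin. Here the solution drops to the level $0$ everywhere at the same instant at which a core at the level $1$ disappears.

Our first result says that this is the only mechanism. For $N\ge3$, call $(a,b)$, with $a\neq b$, a {\it critical pair} for $G$ if
\begin{equation}\label{pair}
\int_I\frac{ds}{|G(s)-G(a)|^{N/(N-2)}}<\infty
\qquad\text{and}\qquad
\int_I\frac{dG(s)}{|s-b|}<\infty,
\end{equation}
where $I$ is the open interval with endpoints $a$ and $b$. For $N\le2$ no pair is critical. We prove that:
\begin{itemize}
\item $G(u)$ is continuous for all bounded solutions to all equations \eqref{eq} {\it if and only if} $G$ has no critical pair;
\item for {\it every} $G$, the discontinuities of $G(u)$ form a set of zero $(N-2)$-dimensional parabolic Hausdorff measure, and $N-2$ cannot be lowered (space-time has parabolic dimension $N+2$);
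\item for every $G$, continuous Dirichlet data are attained continuously.
\end{itemize}
The criterion concerns each individual $G$, and it cannot be expressed through the modulus of continuity of $G$; see Remark \ref{examples}.

\smallskip
Each condition in \eqref{pair} is familiar for the Laplacian. The first goes back to the work of B\'enilan and Crandall \cite{BC} on loss of mass and extinction. The second is the condition for finite speed of propagation \cite{OKC,Pe}. We show that they govern extinction and positivity also for measurable coefficients and irregular $G$ (Propositions \ref{positivity} and \ref{extinction}). We then combine these two facts by a blow-up argument.

Barriers are not available here, and De Giorgi's truncations at fixed levels give constants that depend on the fine structure of $G$. We truncate instead at time-dependent levels, chosen so that the level sets have prescribed measure. The resulting estimates do not depend on $G$. This device is a localized relative of parabolic symmetrization and concentration comparison \cite{Ba,MR,V}. We also use the chain rule of Alt and Luckhaus \cite{AL}, entropy inequalities and defect measures as in \cite{Ca,CP}, and Federer's use of Hausdorff content in blow-up arguments \cite{F}.

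\smallskip
Section 2 contains the definitions and the statements. The continuity results are proved in Section 3, and the discontinuous solutions are constructed in Section 4.

\section{Statement of the main results}

Hypotheses {\bf H1-H3} are assumed throughout. We use the following notation:
\begin{itemize}
\item $v:=G(u)$, and $p:=N/(N-2)$ when $N\ge3$;
\item $\Q_r(x,t):=B_r(x)\times(t-r^2,t)$, and $\Q_r:=\Q_r(0,0)$;
\item $\mathcal P^s$ is the $s$-dimensional Hausdorff measure for the distance $\max\{|x-x'|,|t-t'|^{1/2}\}$, and $\mathcal P^s_\infty$ is the Hausdorff content.
\end{itemize}
Suprema, infima and oscillations of measurable functions are essential ones.

\subsection{Mathematical background}

\begin{definition}\label{def}
A bounded measurable function $u$ is a {\it solution} in an open subset of $\R^{N+1}$ if $\nabla v\in L^2_{\rm loc}$ and there is a vector field $F$ such that
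\begin{equation}\label{sol}
\rho\,\d_tu=\Div F\ \text{ in distributions},\qquad |\nabla v|^2+|F|^2\le\Lambda F\cdot\nabla v\ \text{ a.e.}
\end{equation}
\end{definition}

Bounded weak solutions to \eqref{eq} are solutions in this sense. Conversely, any $F$ as in \eqref{sol} equals $A(x,t)\nabla v$ for a measurable, symmetric, uniformly elliptic matrix $A$. Indeed, where $\nabla v\ne0$ one can take $A=\mathrm{Id}+F\otimes F/(F\cdot\nabla v)-\nabla v\otimes\nabla v/|\nabla v|^2$.

Let $u_*(z)$ and $u^*(z)$ be the essential lower and upper limits of $u$ at $z$. The {\it singular set} of $u$ is
\[
\Sigma(u):=\{z:\ G(u_*(z))<G(u^*(z))\}.
\]
It is empty exactly when $G(u)$ has a continuous representative.

For the Dirichlet problem we add two hypotheses. The first holds in every Lipschitz domain.

\smallskip
{\bf H4.} There is $\delta>0$ such that $|B_r(x_0)\setminus\Omega|\ge\delta r^N$ for $x_0\in\mathcal S$ and $r<1$.

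\smallskip
{\bf H5.} $g\in C(\overline{Q_T})\cap L^2(0,T;H^1(\Omega))$, $u_0\in L^\infty(\Omega)$, and $G(u_0)=g(\cdot,0)$.

\begin{definition}
A solution $u$ in $Q_T$ solves the {\it Dirichlet problem} with data $(g,u_0)$ if $v-g\in L^2(0,T;H^1_0(\Omega))$ and $\rho u(t)\to\rho u_0$ in distributions as $t\to0$.
\end{definition}

\subsection{Continuity results}

\begin{theorem}\label{main}
Let $u$ be a solution and let $z\in\Sigma(u)$. Then $u_*(z)$ and $u^*(z)$, in some order, form a critical pair.

Moreover, suppose that $G$ has no critical pair in a compact interval $J$. Then there is a function $\omega$ with $\omega(0+)=0$, depending only on $N,\Lambda,G,J$, such that every solution in $\Q_r$ with values in $J$ satisfies
\[
\osc_{\Q_{\theta r}}G(u)\le\omega(\theta)\qquad(0<\theta<1).
\]
\end{theorem}

The next two theorems need no condition on $G$ besides {\bf H2}.

\begin{theorem}\label{partial}
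Let $N\ge3$. Every solution satisfies $\mathcal P^{N-2}(\Sigma(u))=0$.
\end{theorem}

\begin{theorem}\label{boundary}
Assume {\bf H4-H5}, and let $u$ solve the Dirichlet problem. Then $G(u)$ has essential limit $g(z_0)$ at every point $z_0$ of $(\mathcal S\times[0,T))\cup(\Omega\times\{0\})$.
\end{theorem}

\subsection{Discontinuity results}

Theorems \ref{main} and \ref{partial} are both optimal.

\begin{theorem}\label{counter}
Let $(a,b)$ be a critical pair for $G$. Then there are a continuous function $\sigma$, bounded between positive constants, and a solution to
\[
\d_tu=\Div\big(\sigma(u)\nabla[G(u)]\big)\quad\text{in }\R^{N+1},
\]
with values between $a$ and $b$, such that $\Sigma(u)=\{0\}$ and $\{u_*(0),u^*(0)\}=\{a,b\}$. The equation can also be written as $\d_tu=\Delta[\tilde G(u)]$, with $d\tilde G=\sigma\,dG$.
\end{theorem}

\begin{theorem}\label{sharp}
Let $N\ge3$ and $0\le s<N-2$. There are a strictly increasing $G$, coefficients satisfying {\bf H1} and {\bf H3} for some $\Lambda$, and a solution $u$ such that $\mathcal P^s(\Sigma(u))>0$.
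\end{theorem}

\begin{corollary}\label{iff}
Let $\Omega$ satisfy {\bf H4}. For a continuous nondecreasing $G$ the following are equivalent.
\begin{itemize}
\item[(i)] $G$ has no critical pair.
\item[(ii)] For all $\Lambda,\rho,\mathbf A$, every solution to \eqref{eq} has $G(u)\in C(Q_T)$.
\item[(iii)] For all $\Lambda,\rho,\mathbf A$ and all data as in {\bf H5}, every solution to the Dirichlet problem has $G(u)\in C(\overline\Omega\times[0,T))$.
\item[(iv)] Whenever the measures $d\tilde G$ and $dG$ are comparable, every solution to $\d_tu=\Delta[\tilde G(u)]$ has $\tilde G(u)\in C(Q_T)$.
\end{itemize}
\end{corollary}

\begin{remark}\label{examples}
If $G$ is locally Lipschitz, the first integral in \eqref{pair} always diverges. So the theorem of \cite{DV} holds for \eqref{eq} in every dimension. If $G^{-1}$ is locally Lipschitz, the second integral always diverges, and continuity holds however poor the modulus of continuity of $G$ is.

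The ternary Cantor function $G$ is H\"older continuous with exponent $\log2/\log3$, and it grows at exactly this rate at $0$. Hence it has a critical pair, for instance $(0,1/2)$, if and only if $N\ge6$. In contrast, $G(s)+\e s$ with $\e>0$ has none in any dimension.
\end{remark}

\begin{remark}
For one fixed operator, such as the Laplacian, we do not claim that a critical pair forces a discontinuity; the statement for the Laplacian is (iv). The modulus $\omega$ comes from compactness and is not explicit. Theorem \ref{boundary} uses {\bf H1} up to $\mathcal S$, so it does not cover the vanishing or unbounded densities of \cite{PS}.
\end{remark}

\section{Continuity results: proofs}

\subsection{Preliminaries}

Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N$, $\Lambda$, and on $\delta$ where it appears. The class of solutions is preserved by parabolic dilations. It is also preserved by $u\mapsto\pm u+{\rm const}$ and by dilations of time alone, with the corresponding changes of $G$. Modifying $G$ outside the range of $u$, we assume $G(\R)=\R$.

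We call a solution {\it normalized} if $u\ge0$ and $G(0)=0$. In that case we set
\[
\beta(k):=\min\{s\ge0:\ G(s)=k\},\qquad\text{so that}\quad\{v<k\}=\{u<\beta(k)\}.
\]
Recall that $\nabla v$, and hence $F$, vanishes a.e.\ on the preimage under $v$ of any null set.

\begin{lemma}\label{chain}
Let $u$ be a normalized solution and let $\phi\ge0$ be Lipschitz with compact support. If $\psi$ is Lipschitz and $\Psi'=-\psi\circ G$, then
\begin{equation}\label{cr}
\iint\rho\,\Psi(u)\,\d_t\phi+F\cdot\nabla(\psi(v)\phi)=0.
\end{equation}
Furthermore, the function
\[
D_\phi(\ell):=\iint\rho\,(\ell-u)_+\d_t\phi+1_{\{v<G(\ell)\}}F\cdot\nabla\phi\qquad(\ell\ge0)
\]
is continuous and nonnegative, and
\begin{equation}\label{defect}
\int_k^{k'}D_\phi(\beta(h))\,dh=\iint_{\{k<v<k'\}}\phi\,F\cdot\nabla v\qquad(0\le k<k').
\end{equation}
\end{lemma}

\begin{proof}
By linearity we may take $\psi$ nonincreasing, so that $\Psi$ is convex. Writing $\delta_\tau f=f(t+\tau)-f(t)$, we have
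\[
-\psi(v(t))\,\delta_\tau u\le\delta_\tau\Psi(u)\le-\psi(v(t+\tau))\,\delta_\tau u,\qquad\rho\,\delta_\tau u=\Div\int_t^{t+\tau}F.
\]
Multiply the inequalities by $\rho\phi/\tau$, integrate, and let $\tau\to0$. This gives \eqref{cr}. The choice $\psi(s)=\int_k^{k'}1_{\{s<h\}}dh$, $\Psi(s)=\int_k^{k'}(\beta(h)-s)_+dh$ gives \eqref{defect}.

The function $D_\phi$ is continuous because $F=0$ a.e.\ on each level set of $v$. By \eqref{defect} and $D_\phi(0)=0$, it is nonnegative at both endpoints of every interval $[\ell_1,\ell_2]=\{s\ge0:G(s)=k\}$. Thus $D_\phi(\ell_i)=\int\phi\,dm_i$ for nonnegative measures $m_1,m_2$. For $\ell_1<\ell<\ell_2$ let
\[
f=\rho\,[(\ell_2-u)_+-(\ell_1-u)_+-(\ell_2-\ell)].
\]
Then $\d_tf=m_1-m_2\le m_1$, and mollifying $f$ we get $\d_tf_+\le m_1$. Since $f_+=\rho[(\ell-u)_+-(\ell_1-u)_+]$, this means $D_\phi(\ell)\ge0$.
\end{proof}

Taking $\psi(s)=-s$ in \eqref{cr} gives the usual energy estimate. It bounds $\nabla v$ in $L^2(B_r\times I)$ in terms of $r$, $|I|$ and the suprema of $u$ and $v$ on $B_{2r}\times I$. In particular, $t\mapsto\int\rho u(t)\zeta$ is H\"older continuous on $\overline I$ for each test function $\zeta(x)$.

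Fix a Lipschitz weight $w(x)\ge0$ with compact support and a Lipschitz function $\psi\ge0$. Put
\[
\mu(\ell,t):=\int_{\{u(t)<\ell\}}\rho w\,dx,\qquad\mu_k(t):=\mu(\beta(k),t).
\]
Let $P(k,t)$ and $e(k,t)$ be the densities of the images under $v(\cdot,t)$ of the measures $w|\nabla v|\,dx$ and $F\cdot\nabla(\psi(v)w)\,dx$. By the coarea formula, $P(k,t)$ is a.e.\ the perimeter of $\{v(t)<k\}$ with weight $w$.

A bar denotes convolution in time with a mollifier $\eta\ge0$, and $D(\ell,t)$ denotes $D_\phi(\ell)$ for $\phi(x,s)=w(x)\eta(t-s)$. Apply \eqref{cr} to the function $(\psi(s)-\psi(G(\lambda)))1_{\{s<G(\lambda)\}}$, and add $\psi(G(\lambda))$ times the definition of $D(\lambda,t)$. We obtain
\begin{equation}\label{level}
\d_t\int_0^\lambda\psi(G(\ell))\,\bar\mu(\ell,t)\,d\ell=-\psi(G(\lambda))\,D(\lambda,t)+\int_0^{G(\lambda)}\bar e(k,t)\,dk.
\end{equation}
By \eqref{defect} and the Cauchy--Schwarz inequality,
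\begin{equation}\label{cs}
\Big(\int_k^{k'}\bar P(h,t)\,dh\Big)^2\le\Lambda^2\ \overline{\int_{\{k<v<k'\}}\rho w\,dx}\ \int_k^{k'}D(\beta(h),t)\,dh.
\end{equation}

The next inequality is what allows truncation at moving levels.

\begin{lemma}\label{rank}
Let $G(L)>\sup v$. Let $H$ be concave and $C^1$ on $[0,\int\rho w]$, and $C^2$ in the interior. Then, in distributions,
\[
\frac d{dt}\int_0^L\psi(G(\ell))H(\mu(\ell,t))\,d\ell\le\int_0^{G(L)}\big[H'(\mu_k)\,e+\Lambda^{-2}\psi(k)H''(\mu_k)P^2\big]dk,
\]
where $H''$ is taken to be $0$ at the endpoints.
\end{lemma}

\begin{proof}
For fixed $t$, the function $f(\ell)=H'(\bar\mu(\ell,t))$ is nonincreasing. Since $D(0,t)=D(L,t)=0$, formula \eqref{level} and an integration by parts give
\[
\frac d{dt}\int_0^L\psi(G)H(\bar\mu)\,d\ell=\int_0^{G(L)}H'(\bar\mu_k)\,\bar e\,dk+\int_0^L\psi(G)\,D\,df.
\]
The measure $df$ is nonpositive. Keeping only the absolutely continuous part of its image under $G$, we bound the last integral from above by
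\[
\int_0^{G(L)}\psi(k)D(\beta(k),t)H''(\bar\mu_k)\,\d_k\bar\mu_k\,dk.
\]
By \eqref{cs}, $\bar P^2\le\Lambda^2D(\beta(k),t)\,\d_k\bar\mu_k$ for a.e.\ $k$. This proves the inequality for the barred quantities. Along a sequence of mollifiers these converge a.e.\ and in $L^1_{\rm loc}$. We pass to the limit, using Fatou's lemma for the nonpositive term.
\end{proof}

We now prove three local estimates. Two of them use the condition
\begin{equation}\label{meas}
|\{v(t)\ge k\}\cap B_1|\ge\delta,\qquad|\{v(t)<k\}\cap B_R|\le\alpha.
\end{equation}

\begin{lemma}\label{lemA}
Let $u$ be a normalized solution in $B_2\times I$, and let \eqref{meas} hold with $R=2$ for $t$ in a measurable set $J\subset I$. Let $\psi$ be Lipschitz and nonincreasing, with $\psi=0$ on $[k,\infty)$ and $\psi^2\le|\psi'|$ a.e. Set
\[
\Theta(h)=\int_h^\infty|\psi'|^{1/2},\qquad Z=\int_0^\infty\psi(G(\ell))\,d\ell,\qquad\gamma=\frac1{2N+2}.
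\]
Then
\[
\int_J\|\Theta(v(t))\|^2_{L^\infty(B_1)}\,dt\le C\alpha^\gamma(|I|+Z).
\]
\end{lemma}

\begin{proof}
We may assume $0<\alpha\le|B_2|$. Let $r_j=1+2^{-j}$ and $\alpha_j=\Lambda\alpha\,16^{-j/\gamma}$. Let $\zeta_j$ be a standard cutoff between $B_{r_{j+1}}$ and $B_{r_j}$, and take $w=w_j=\zeta_j^{2/\gamma}$. Define
\[
k_j(t)=\max\{h\le k:\ \mu_h(t)\le\alpha_j\}.
\]
We use Lemma \ref{rank} with a smooth concave $H$ such that $H(s)=s$ on $[0,\alpha_j]$ and $H'=0$ on $[2\alpha_j,\infty)$. The integral being differentiated lies between $0$ and $2\alpha_jZ$. The right-hand side is at most $\int H'(\mu_{v})F\cdot\nabla(\psi(v)w)\,dx$, and by Young's inequality
\[
F\cdot\nabla(\psi(v)w)\le-c\,w|\nabla\Theta(v)|^2+C4^jw^{1-\gamma}.
\]
At each time, the set where $H'(\mu_v)F\ne0$ has $\rho w\,dx$-measure at most $2\alpha_j$. By H\"older's inequality, the integral of $w^{1-\gamma}$ over this set is at most $C\alpha_j^{1-\gamma}$. Hence $f_j=(\Theta(v)-\Theta(k_j(t)))_+$ satisfies
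\[
\int_I\int_{B_{r_{j+1}}}|\nabla f_j|^2\le C4^j\alpha_j^{1-\gamma}(|I|+Z).
\]

Let $t\in J$. Then $f_j$ vanishes on a subset of $B_1$ of measure at least $\delta$. If $k_{j+1}<k_j$, the set $\{v\le k_{j+1}\}\cap B_{r_{j+1}}$ has measure at least $\alpha_{j+1}/\Lambda$. The Sobolev--Poincar\'e inequality with exponent $2/(1-2\gamma)=2+2/N$ therefore gives
\[
\big(\Theta(k_{j+1})-\Theta(k_j)\big)_+^2\,\alpha_{j+1}^{1-2\gamma}\le C\int_{B_{r_{j+1}}}|\nabla f_j|^2.
\]
It follows that $\|(\Theta(k_{j+1})-\Theta(k_j))_+\|^2_{L^2(J)}\le C4^{-j}\alpha^\gamma(|I|+Z)$. On $J$ we have $k_0=k$. Also $\limsup_jk_j(t)\le\inf_{B_1}v(t)$, because $\alpha_j\to0$. Summing over $j$ proves the lemma.
\end{proof}

One admissible choice, which we use twice, is
\begin{equation}\label{linear}
\psi(h)=(k-h)_+/k^2,\qquad\Theta(h)=(1-h/k)_+,\qquad Z\le\beta(k)/k.
\end{equation}

Lemma \ref{lemA} gives pointwise bounds on a set of times of positive measure. The next lemma, a variant of De Giorgi's lemma with initial data, carries them forward. By ``$u(t_0)\ge\ell$ in $B_1$'' we mean that the average of $(\ell-u)_+$ over $B_1\times(t_0,t_0+\tau)$ tends to $0$ with $\tau$. For a.e.\ $t_0$ this agrees with the literal meaning.

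\begin{lemma}\label{lemP}
There is $c_*=c_*(N,\Lambda)>0$ with the following property. Let $u$ be a normalized solution in $B_1\times(t_0,t_1)$ with $u(t_0)\ge\ell>0$ in $B_1$. If $(t_1-t_0)G(\ell)\le c_*\ell$, then $u\ge\ell/2$ in $B_{1/2}\times(t_0,t_1)$.
\end{lemma}

\begin{proof}
Let $\tau=t_1-t_0$, $k=G(\ell)$, $r_j=(1+2^{-j})/2$ and $\ell_j=r_j\ell$. Set
\[
S_j=\sup_t|\{u(t)<\ell_j\}\cap B_{r_j}|,\qquad f=(G(\ell_j)-v)_+\le k.
\]
Take cutoffs $\zeta_1,\zeta_2,\zeta_3$ between $B_{r_{j+1}}$ and $B_{r_j}$, each equal to $1$ on the support of the next. There is no initial term in \eqref{cr} for $\psi(v)=f$, so $\iint|\nabla(f\zeta_i)|^2\le C\iint f^2|\nabla\zeta_i|^2$. We use this for $\zeta_2$, then the Faber--Krahn inequality, and then the same estimate for $\zeta_1$:
\[
\iint|\nabla(f\zeta_2)|^2\le C4^j\iint(f\zeta_1)^2\le C4^jS_j^{2/N}\iint|\nabla(f\zeta_1)|^2\le C16^jk^2\tau S_j^{1+2/N}.
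\]
Since $D_\phi(\ell_j)\ge0$ for all $\phi\geq0$,
\[
\sup_t\int\rho(\ell_j-u)_+\zeta_3\le C2^j\iint|\nabla(f\zeta_2)|\le C8^jk\tau S_j^{1+1/N}.
\]
Thus $S_{j+1}\le Cc_*16^jS_j^{1+1/N}$. As $S_0\le|B_1|$, we get $S_j\to0$ if $c_*$ is small.
\end{proof}

The third estimate improves \eqref{meas} at almost all later times.

\begin{lemma}\label{lemB}
Let $1\le r<R\le4$ and $0<\kappa<k$. Let $u$ be a normalized solution in $B_R\times(t_0,t_1)$ which satisfies \eqref{meas} for a.e.\ $t$. Then, for a.e.\ $t>t_0+\Lambda(R-r)^2\beta(k)/\kappa$,
\[
|\{u(t)<\beta(\kappa)/2\}\cap B_r|\le\frac{C\alpha^{1+2/N}}{(R-r)^2\log\frac{k+\kappa}{2\kappa}}.
\]
\end{lemma}

\begin{proof}
Let $\psi(h)=1/(h+\kappa)$ and $E=\alpha/(R-r)^2$. Let $w=\zeta^2$, where $\zeta$ is a radially nonincreasing cutoff between $B_r$ and $B_R$. For a.e.\ $h<k$,
\begin{equation}\label{two}
\int_0^h\bar e\le CE,\qquad\bar P(h,t)\ge c\,\alpha^{-1/N}\bar\mu_h(t).
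\end{equation}
The first inequality follows from $F\cdot\nabla(\psi(v)\zeta^2)\le C|\nabla\zeta|^2$. For the second, write $w$ as an average of the functions $1_{B_s}$, $r\le s\le R$. Then use \eqref{meas} and the relative isoperimetric inequality in each $B_s$.

With $C_0$ to be chosen, define
\begin{gather*}
m(h)=\frac{C_0E\alpha^{2/N}}{\log\frac{k+\kappa}{h+\kappa}}\qquad(0\le h<k),\\
W(t)=\max_{0\le\lambda<\beta(k)}\int_0^\lambda\psi(G(\ell))\big[\bar\mu(\ell,t)-m(G(\ell))\big]d\ell.
\end{gather*}
The maximum exists since $m(h)\to\infty$ as $h\to k$. The function $W$ is Lipschitz, and $0\le W\le\Lambda\alpha\beta(k)/\kappa$.

Suppose that $W(t)>0$ and that $W'(t)$ exists. Let $\lambda>0$ be the largest maximizer and let $h=G(\lambda)$. Since $\bar\mu$ is left continuous in $\ell$, we have $\bar\mu(\lambda,t)\ge m(h)$. There are also $\lambda_i\downarrow\lambda$ with $\bar\mu(\lambda_i,t)<m(h_i)$, where $h_i=G(\lambda_i)$. Hence $h_i>h$ and
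\[
\overline{\int_{\{h<v<h_i\}}\rho w}\le m(h_i)-m(h).
\]
Use \eqref{cs} and \eqref{two} on $(h,h_i)$, divide by $(h_i-h)^2$, and let $i\to\infty$. By the continuity of $D$,
\[
\psi(h)D(\lambda,t)\ge c\,\alpha^{-2/N}\psi(h)\,m(h)^2/m'(h)=cC_0E.
\]
Now $W'(t)$ equals the left-hand side of \eqref{level}. So $W'(t)\le-E$ if $C_0$ is large.

Therefore $W$ vanishes after a time $\Lambda\alpha\beta(k)/(\kappa E)$. For $\lambda=\beta(\kappa)$ we have $1/(2\kappa)\le\psi\circ G\le1/\kappa$ on $[0,\lambda]$. Thus $W(t)=0$ implies $\bar\mu(\lambda/2,t)\le4m(\kappa)$. We conclude by removing the mollification.
\end{proof}

\subsection{Positivity and extinction}

We call a sequence $u_n$ {\it admissible} if the $u_n$ are uniformly bounded normalized solutions with the same $\Lambda$, and their nonlinearities $G_n$ converge locally uniformly to some $G$ with $G(\R)=\R$. The densities $\rho_n$ and the domains may depend on $n$. For large $n$,
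\begin{equation}\label{betan}
\beta(h/2)\le\beta_n(h)\le\beta(2h),
\end{equation}
uniformly for $h$ in compact subsets of $(0,\infty)$.

\begin{proposition}\label{positivity}
Let $u_n$ be admissible in $B_{4R}\times(-\delta,0)$, with
\[
|\{u_n(t)\ge\delta\}\cap B_R|\ge\delta\quad\text{for a.e. }t.
\]
If $\int_0^1dG(s)/s=\infty$, then there is $\e>0$ such that $u_n\ge\e$ in $\Q_\e$ for all large $n$.
\end{proposition}

\begin{proof}
After scaling and decreasing $\delta$, we may take $R=1$. Note that $G>0$ on $(0,\infty)$. For $k<G(\delta)$, the first half of \eqref{meas} holds for large $n$.

\smallskip
{\it Case 1: $\liminf_{s\to0+}G(s)/s<M<\infty$.} Fix $k=G(\delta)/2$ and $\tau\le\delta/2$ with $2\tau M\le c_*$. We have
\begin{equation}\label{div}
\int_0^k\frac{dh}{\beta(h)+h}=\infty.
\end{equation}
Otherwise $h/(\beta(h)+h)\to0$ as $h\to0$. Then $h\le\beta(h)$ near $0$, and $\int_0dG(s)/s=\int_0dh/\beta(h)$ would converge.

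Apply Lemma \ref{lemA} with $J=I=(-2\tau,-\tau)$ and
\[
\psi(h)=\int_h^k\frac{ds}{(\beta_n(s)+s+\e)^2}\qquad(0\le h\le k).
\]
Since $\beta_n$ is increasing, $\psi(h)\le(\beta_n(h)+h+\e)^{-1}=|\psi'(h)|^{1/2}$. Also $Z=\int_0^k\beta_n|\psi'|\le\Theta(0)$. So there is $t_n\in I$ such that
\[
\Theta(v_n(t_n))^2\le C(1+\Theta(0)/\tau)\quad\text{in }B_1.
\]
By \eqref{div} and \eqref{betan}, we can fix $\e$ so that $\Theta(0)$ is as large as we wish for all large $n$. Then $\Theta(v_n(t_n))\le\Theta(0)-1$. As $|\Theta'|\le1/\e$, this gives $v_n(t_n)\ge\e$ in $B_1$. Choose $\ell>0$ with $G(\ell)<\min\{\e,M\ell\}$. Then $u_n(t_n)\ge\ell$ in $B_1$, and Lemma \ref{lemP} gives $u_n\ge\ell/2$ in $B_{1/2}\times(-\tau,0)$.

\smallskip
{\it Case 2: $G(s)/s\to\infty$ as $s\to0+$.} Put $r_j=2+2^{-j}$, $\sigma_j=2^{-j-3}$ and $\alpha_{j+1}=C_18^j\alpha_j^{1+2/N}$, where $C_1=C_1(N,\Lambda,\delta)$ is large. Fix $\alpha_0$ so small that $C_1\alpha_j^\gamma\le\sigma_j^2$ for all $j$. Fix $\theta\in(0,1)$ so small that the bound in Lemma \ref{lemB}, with $R=4$, $r=3$, $\alpha=|B_4|$ and $\kappa=\theta k$, is at most $\alpha_0$.

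Let $k<G(\delta)$ be small, and set
\[
\nu=\sup_{0<h\le2k}\beta(h)/h,\qquad k_0=\tfrac12G\big(\tfrac12\beta(\theta k/2)\big)>0.
\]
Note that $\nu\to0$ as $k\to0$. Define $\kappa_j=(1-\sigma_j)k_j$, $k_{j+1}=(1-\sigma_j)\kappa_j$ and $\lambda_j=\beta_n(\kappa_j)$. All $k_j$ are at least $k_0/2$. For large $n$, \eqref{betan} gives $\beta_n(h)\le2\nu h$ on $[k_0/2,k]$ and $\lambda_j\ge\beta(k_0/4)>0$. It also gives $\{v_n<k_0\}\subset\{u_n<\beta_n(\theta k)/2\}$. Thus, by Lemma \ref{lemB}, the estimate
\begin{equation}\label{ind}
|\{v_n(t)<k_j\}\cap B_{r_j}|\le\alpha_j\quad\text{for a.e. }t>t_j
\end{equation}
holds for $j=0$, with $t_0=-\delta+C\nu/\theta$.

Suppose that \eqref{ind} holds for some $j$ and that $G_n(\lambda_j/2)\ge k_{j+1}$. Then Lemma \ref{lemB}, with $k_j$ and $\kappa_j$, gives \eqref{ind} for $j+1$, with $t_{j+1}=t_j+C4^{-j}\nu$. In this case we also have $\lambda_{j+1}\le\lambda_j/2$. Since the $\lambda_j$ are bounded from below, we reach an index $j$ for which \eqref{ind} holds and $G_n(\lambda_j/2)<k_{j+1}$.

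For this $j$ let $\tau=c_*\lambda_j/(4\kappa_j)\le C\nu$. Use Lemma \ref{lemA} and \eqref{linear} at the level $\kappa_j$. Every subinterval of $(t_j,0)$ of length $\tau$ contains a time at which $(1-v_n/\kappa_j)_+^2\le C_1\alpha_j^\gamma\le\sigma_j^2$ in $B_1$. At that time $v_n\ge k_{j+1}$, and so $u_n\ge\lambda_j/2$ in $B_1$. By Lemma \ref{lemP}, $u_n\ge\lambda_j/4$ in $B_{1/2}$ for a further time $2\tau$. Hence $u_n\ge\beta(k_0/4)/4$ in $B_{1/2}\times(t_j+\tau,0)$. Finally, $t_j+\tau\le-\delta/2$ if $k$ was chosen small enough.
\end{proof}

\begin{proposition}\label{extinction}
Let $u\not\equiv0$ be a normalized solution in $\R^N\times(-T,0)$ such that $u(t)\to0$ in $L^1_{\rm loc}$ as $t\to0$. Then $N\ge3$ and $\int_0^1G(s)^{-p}ds<\infty$.
\end{proposition}

\begin{proof}
We may take $T=1$. The energy estimate is uniform over unit balls. Hence Lemmas \ref{chain} and \ref{rank} also hold with the weights $e^{-|x|/R}$.

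Take $\psi(v)=1+\sup v-v$ and $\Psi(0)=0$ in \eqref{cr}, so that $-\Psi(u)\ge u$. By Young's inequality,
\begin{equation}\label{cap}
\int\rho\,u(t)\zeta^2\le C_u|t|\int|\nabla\zeta|^2,
\end{equation}
where $C_u$ depends also on $\sup v$. If $N\le2$, the right-hand side can be made arbitrarily small with $\zeta=1$ on any given ball. So $N\ge3$. Moreover,
\[
y_R(t):=\int\rho\,u(t)e^{-|x|/R}dx\le CC_u|t|R^{N-2}.
\]

\smallskip
{\it Step 1: a corrected mass.} We construct $K=K(N,\Lambda)\ge2$ and, for $0<r\le R$, functions $Y_{r,R}(t)$ with the following properties, where $d_R:=y_{KR}-y_R$:
\begin{gather}
y_R\le Y_{r,R}\le Cy_{KR},\qquad\tfrac12d_R\le Y_{r,KR}-Y_{r,R}\le C(d_R+d_{KR}),\label{Ya}\\
Y_{r,R}'\ge-C(R/r)^{1/2}R^{N-2}\,G\big(C(R/r)^{1/2}R^{-N}d_R\big).\label{Yb}
\end{gather}

For a set $E$ let $a_R(E)=\int_E\rho e^{-|x|/R}$, and let $P_R(E)$ be its perimeter with weight $e^{-|x|/R}$. The divergence theorem for the field $e^{-|x|}x/(1+|x|)$ gives $a_1\le C(P_1+|E\cap B_{2N+1}|)$. By the relative isoperimetric inequality and scaling, there are $c_0$ and $C_0\ge1$ such that
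\begin{equation}\label{cheeger}
a_R\le C_0RP_R\quad\text{whenever }a_R\le c_0R^N.
\end{equation}
Set
\[
q=1+2\Lambda^3C_0,\quad K=4q,\quad\e=\frac1{8qN},\quad A=4(qN+1),\quad\nu=\frac1{4A}.
\]
At least half of $a_K$ comes from outside the ball of radius $ca_K^{1/N}$. Since $a_K\le C$, it follows that
\begin{equation}\label{bath}
a_K^q\le Ca_K^2\le C(a_K-a_1).
\end{equation}
Define $H$ by $H(0)=0$, $H'(0)=1$ and $H''(a)=\min\{a^{\e-1},a^{-1-\nu/N}\}$. Then $1\le H'\le C$. With $E_\ell=\{u(t)\ge\ell\}$, put
\[
Y_{r,R}(t)=\int_0^\infty\Big[r^NH\big(r^{-N}a_R(E_\ell)\big)+c_1R^N\big(R^{-N}a_{KR}(E_\ell)\big)^q\Big]d\ell.
\]
By \eqref{bath}, the second term contributes at most $d_R/2$ if $c_1$ is small. This proves \eqref{Ya}.

For \eqref{Yb} we may scale to $R=1$. Let $\theta=r^\nu\le1$. On the range of $a_1$, the second derivative of $r^NH(r^{-N}a)$ is at least $c\theta a^{\e-1}$. Apply Lemma \ref{rank}, with $\psi=1$, to the negatives of the two terms of $Y_{r,1}$, which are concave in $\mu=\int\rho w-a$. Since $|e|\le\Lambda P_R/R$ for the weight $e^{-|x|/R}$, we get $Y_{r,1}'\ge\int_0^\infty\mathcal I\,dk$. Here
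\[
\mathcal I=c\theta a_1^{\e-1}P_1^2-CP_1+c_1q\,a_K^{q-2}P_K\Big(\frac{q-1}{\Lambda^2}P_K-\frac\Lambda Ka_K\Big)
\]
is evaluated at $E=\{v(t)\ge k\}$, and $\mathcal I=0$ if $E$ or its complement is null. By Young's inequality, $\mathcal I\ge-C/\theta$.

We claim that $\mathcal I\ge0$ if $a_K\le c\theta^A$. In this case the last term of $\mathcal I$ is at least $ca_K^q$, by \eqref{cheeger}. We may assume $P_1\le Ca_1^{1-\e}/\theta$, since otherwise the first two terms have a nonnegative sum. Let $U$ be a unit cube at distance $s$ from the origin, and let $0<\tau\le1/2$. Then
\[
|E\cap U|\le C\tau\,{\rm Per}(E;U)+\big(\tau^{-N}|E\cap U|\big)^{2q},\qquad|E\cap U|\le Ce^{s/K}a_K.
\]
Indeed, the first inequality is isoperimetric if $|E\cap U|\le\tau^N$, and trivial otherwise. Multiplying by $e^{-s}$ and summing over a grid of cubes, we find
\[
a_1\le C\tau P_1+C\tau^{-2qN}a_K^{2q}.
\]
The choice $\tau=c\theta a_1^\e$ gives $a_K^q\ge c\theta^{qN}a_1^{5/8}$. On the other hand, $P_1\le Ca_1^{7/8}/\theta$. Since $a_1\le a_K\le c\theta^A$, the claim follows.

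If $a_K(\{v\ge k\})>c\theta^A$, then \eqref{bath} gives $d_1\ge c\beta(k)\theta^{2A}$, and so $k\le G(C\theta^{-2A}d_1)$. As $\theta^{-1}\le\theta^{-2A}=r^{-1/2}$, we obtain \eqref{Yb}.

\smallskip
{\it Step 2: a moving radius.} Let $m(R)=\int_{-1}^0y_R\,dt$. This function is positive and increasing, and $m(R)R^{2-N}$ is bounded. Fix $r=K^i$ with $i\ge0$, and let $R$ range over $r,Kr,K^2r,\dots$. Write $Y_R=Y_{r,R}$. For $\ell>0$ put
\[
f(R)=\ell r^N(R/r)^{N-1/2},\qquad W(t)=\max_R\,[Y_R(t)-f(R)].
\]
Only finitely many $R$ can be maximizers, because $Y_R=O(R^{N-2})$. Let $R(t)$ be the largest maximizer, and let $R^*$ be its essential supremum.

For $R\ge R(t)$, \eqref{Ya} gives $d_R/2\le Y_{KR}-Y_{R(t)}\le f(KR)$. Hence, by \eqref{Yb}, for a.e.\ $t$,
\begin{equation}\label{Yc}
Y_R'(t)\ge-X(R/r)^{N-3/2}\quad\text{if }R\ge R(t),\qquad X:=C_3r^{N-2}G(C_2\ell).
\end{equation}
We choose $\ell=\ell_i$ so that $X=m(r)/2$.

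By \eqref{Yb}, each $Y_R$ is nondecreasing up to a linear function, and hence so is $W$. Their increments are therefore at least the integrals of their pointwise derivatives. Moreover, $W'=Y'_{R(t)}$ a.e., $Y_R(0-)=0$ and $W(0-)=-f(r)$. Thus
\[
y_r(t)\le W(t)-W(0-)\le\frac{m(r)}2\int_{-1}^0(R(s)/r)^{N-3/2}ds.
\]
Integrating in $t$, we get $\int_{\{R(s)>r\}}(R(s)/r)^{N-3/2}ds\ge1$. In particular, $R^*>r$. When $R(s)=R>r$, we have
\[
f(R)/2\le f(R)-f(R/K)\le Y_R-Y_{R/K}\le C(d_{R/K}+d_R).
\]
It follows that
\begin{equation}\label{first}
\ell r^N\le C\sum_{r\le R\le R^*}\frac rR\,[m(KR)-m(R)].
\end{equation}
Also, \eqref{Yc} applies to $R^*$ at almost all times. Hence $f(R^*)/2\le\sup_tY_{R^*}\le X(R^*/r)^{N-3/2}$, that is,
\begin{equation}\label{second}
\ell r^N\le m(r)\,r/R^*.
\end{equation}
We use \eqref{first} if $m(KR^*)\le2m(r)$, and \eqref{second} otherwise. In both cases
\[
\frac{\ell r^N}{m(r)^p}\le C\sum_{R\ge r}\frac rR\,\big[m(R)^{1-p}-m(KR)^{1-p}\big].
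\]
The right-hand side has a finite sum over $r=K^i$, by telescoping.

Let $k_i=G(C_2\ell_i)=m(K^i)K^{i(2-N)}/(2C_3)$. We have shown that $\sum_i\ell_ik_i^{-p}<\infty$. The $k_i$ are bounded, so $\ell_i\to0$. Given $0<s\le C_2\ell_0$, let $i$ be the last index with $s\le C_2\ell_i$. Then $G(s)\ge k_{i+1}\ge K^{2-N}k_i$. Therefore $G(s)^{-p}\le C\sum_ik_i^{-p}1_{\{s\le C_2\ell_i\}}$, which is integrable.
\end{proof}

\subsection{Proofs of the Theorems}

We first record a compactness property.

\begin{lemma}\label{compact}
Let $u_n$ be admissible in $\Q_{R_n}$, with $R_n\to\infty$. Along a subsequence, $\rho_n\to\rho$ and $\rho_nu_n\to\rho u$ weakly-$*$, where $u$ is a normalized solution in $\R^N\times(-\infty,0)$ with density $\rho$ and nonlinearity $G$. For every test function $\zeta(x)$, we have $\int\rho_nu_n(t)\zeta\to\int\rho u(t)\zeta$ locally uniformly for $t\le0$. The analogous statement holds for domains which exhaust $\R^{N+1}$.
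\end{lemma}

\begin{proof}
By the energy estimate, we may assume that $v_n$, $\nabla v_n$ and $F_n$ converge weakly in $L^2_{\rm loc}$ to $v$, $\nabla v$ and $F$, with $\rho\,\d_tu=\Div F$. The same estimate makes the functions $\int\rho_nu_n(t)\zeta$ equicontinuous. Testing with $\phi\,\delta_\tau v_n$ gives $\iint\rho_n\phi\,\delta_\tau u_n\,\delta_\tau v_n=O(\tau)$. The $G_n$ are locally equicontinuous, so $|\delta_\tau v_n|^2\le\e+C_\e\,\delta_\tau u_n\,\delta_\tau v_n$ for every $\e>0$. Hence $v_n\to v$ strongly in $L^2_{\rm loc}$.

From $\rho_n(u_n-s)(v_n-G_n(s))\ge0$ we get $(u-s)(v-G(s))\ge0$ for all $s$. So $v=G(u)$. Let $\Phi_n(s)=\int_0^sG_n$ and $\Phi(s)=\int_0^sG$. By convexity,
\[
G_n(u)(u_n-u)\le\Phi_n(u_n)-\Phi_n(u)\le v_n(u_n-u),
\]
and so $\rho_n\Phi_n(u_n)\to\rho\,\Phi(u)$ weakly. The proof of \eqref{cr} did not use the inequality in \eqref{sol}, so \eqref{cr} holds for $u$. Comparing it with \eqref{cr} for $u_n$, with $\psi(s)=-s$, we find that $F_n\cdot\nabla v_n\to F\cdot\nabla v$ in distributions. The inequality in \eqref{sol} now follows by lower semicontinuity.
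\end{proof}

\begin{proposition}\label{blowup}
In the setting of Lemma \ref{compact}, suppose that $u_n\le L_n\to L$ and $G(L)>0$. Suppose also that, for every $\e>0$,
\begin{equation}\label{persist}
\inf_{\Q_\e}u_n\to0,\qquad\sup_{\Q_\e}u_n\to L.
\end{equation}
Then, after passing to a subsequence and possibly replacing $u_n$ by $L_n-u_n$, the pair $(0,L)$ is critical for $G$, and the limit $u$ vanishes at $t=0$.
\end{proposition}

\begin{proof}
{\it Step 1.} Let $k=G(L)/3$, $T=(L+1)/\e$ and $I=(-T-1,-1)$, with $\e$ to be fixed. At each time, one of the inequalities $v_n\ge k$ and $G_n(L_n)-v_n\ge k$ holds on at least half of $B_1$. By symmetry, we may assume that the first does so for at least half of the times in $I$. Apply Lemma \ref{lemA} with
\[
\psi(h)=\Big(\frac1{h+\e}-\frac1{k+\e}\Big)_+,\qquad\Theta(h)=\log_+\frac{k+\e}{h+\e},\qquad Z\le T.
\]
At some $t_n\in I$ we have $\Theta(v_n)\le C$ in $B_1$, with $C$ independent of $\e$. We fix $\e$ in advance so that $\Theta(\e)>C$. Then $v_n(t_n)\ge\e$ in $B_1$. Hence $u_n(t_n)\ge\ell$ in $B_1$ for every small $\ell>0$ and all large $n$.

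{\it Step 2.} Suppose that $\liminf_{s\to0+}G(s)/s=0$. Then we can choose $\ell$ with $(T+1)G(\ell)<c_*\ell$. Lemma \ref{lemP} gives $u_n\ge\ell/2$ in $\Q_{1/2}$, contrary to \eqref{persist}. So the lower limit is positive. Since $\int_0^\ell dG(s)/s\ge G(\ell)/\ell$ for all $\ell$, it follows that $\int_0^1dG(s)/s=\infty$.

{\it Step 3.} Suppose that $\int\rho u(0)\zeta>0$ for some test function $\zeta\ge0$. By Lemma \ref{compact}, $\int\rho_nu_n(t)\zeta$ is bounded away from zero for $t$ near $0$ and $n$ large. Since the $u_n$ are uniformly bounded, Proposition \ref{positivity} applies, and it contradicts \eqref{persist}. Thus $u(0)=0$. By Step 1 and Lemma \ref{compact}, $u\not\equiv0$ in $\R^N\times(-T-1,0)$. Proposition \ref{extinction} now gives $N\ge3$ and $\int_0^LG(s)^{-p}ds<\infty$.

{\it Step 4.} Since $u(0)=0$, the sequence $L_n-u_n$ satisfies the measure hypothesis of Proposition \ref{positivity}. By \eqref{persist}, it does not satisfy the conclusion. Hence $\int_0^LdG(s)/(L-s)<\infty$.
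\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
We first show that
\begin{equation}\label{past}
u_*(z)=\lim_{r\to0}\inf_{\Q_r(z)}u,\qquad u^*(z)=\lim_{r\to0}\sup_{\Q_r(z)}u.
\end{equation}
Suppose that $u\ge u_*(z)+\ell$ in some $\Q_r(z)$, with $\ell>0$. Near $z$, the function $u-u_*(z)+\ell/4$ is a normalized solution. Apply Lemma \ref{lemP} in a small ball, starting just before the time of $z$. It gives $u\ge u_*(z)+\ell/4$ in a neighborhood of $z$, which is absurd. The second identity is symmetric.

Let $z\in\Sigma(u)$ and $r_n\to0$. Rescale $u$ parabolically about $z$ by $r_n$, and subtract its infimum over $\Q_{\sqrt{r_n}}(z)$. By \eqref{past}, Proposition \ref{blowup} applies. The limit nonlinearity is $G(u_*(z)+\cdot)-G(u_*(z))$, and $L=u^*(z)-u_*(z)$. This proves the first assertion.

If the second assertion fails, there are solutions $u_n$ in $\Q_1$ with values in $J$, and $\theta_n\to0$, such that $\osc_{\Q_{\theta_n}}G(u_n)$ is bounded away from zero. Choose integers $R_n\to\infty$ with $R_n^{-2R_n}\ge\theta_n$. The oscillations of $u_n$ over the cylinders of radii $R_n^{-2j}$, $0\le j\le R_n$, are monotone in $j$. So two consecutive ones differ by at most $|J|/R_n$. Rescale these two cylinders to $\Q_{R_n}$ and $\Q_{1/R_n}$, and subtract the infimum over the larger one. A subsequence satisfies the hypotheses of Proposition \ref{blowup}, which yields a critical pair in $J$.
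\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{partial}]
By Theorem \ref{main} and symmetry, it suffices to consider the points $z$ for which $(u_*(z),u^*(z))$ is critical in this order. The reversed pair is then not critical. Indeed, the first condition in \eqref{pair} forces $|G(s)-G(a)|\ge|s-a|^{1/p}$ for $s\in I$ near $a$.

Such points are covered by countably many sets $E$, each defined by
\[
u_*(z)<\ell_1,\qquad\ell_3<u^*(z)<L':=2\ell_3-\ell_2,
\]
where $\ell_1<\ell_2<\ell_3$ are rational and $G(\ell_1)<G(\ell_2)$. Fix one such $E$.

\smallskip
{\it Step 1: blow-up.} Let $z\in E$ and $r_n\to0$. Let $E_n$ be the part of $E$, rescaled about $z$ by $r_n$, which lies in $\overline{B_1}\times[-1/n,1]$. We claim that $\mathcal P^{N-2}_\infty(E_n)\to0$.

We may assume $u_*(z)=0=G(0)$, so that $\ell_1>0$. Let $u_n$ be the rescaled solutions; they are normalized up to additive constants tending to $0$. Along a subsequence, $u_n$ converges as in Lemma \ref{compact} to a solution $u_\infty\ge0$ in $\R^{N+1}$. We may also assume that $\overline{E_n}$ converges in Hausdorff distance to a compact set $E_\infty\subset\{t\ge0\}$.

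By Proposition \ref{blowup}, $u_\infty(0)=0$. Let $M=\sup_{t>0}u_\infty$. If $M>0$, then Lemma \ref{lemP}, applied to $M-u_\infty$ in arbitrarily large balls, gives $M\le M/2$. So $u_\infty=0$ for $t>0$.

Next we show that there is $\nu>0$ such that
\begin{equation}\label{density}
\iint_{\Q_r(z')}u_\infty\ge\nu r^{N+2}\qquad(z'\in E_\infty,\ 0<r\le1).
\end{equation}
Take $z_n=(x_n,t_n)\in E_n$ with $z_n\to z'$. For large $n$, the function $L'-u_n$ is a normalized solution on any given bounded set. Fix a small $\tau>0$, depending only on $N,\Lambda,G$ and the $\ell_i$. Suppose that $\{u_n>\ell_1\}$ fills a small enough fraction of $\Q_r(z_n)$, in terms of the same data. We apply Lemma \ref{lemA} and \eqref{linear} to $L'-u_n$ in $B_r(x_n)\times(t_n-\tau r^2,t_n)$, with $k=G(L')-G(\ell_1)$. By Chebyshev's inequality, \eqref{meas} holds after scaling, with $\alpha$ small, for half of these times. Since $G(\ell_1)<G(\ell_2)$, we get a time at which $u_n\le\ell_2$ in $B_{r/2}(x_n)$. Lemma \ref{lemP} then gives $u_n\le(L'+\ell_2)/2=\ell_3$ in a neighborhood of $z_n$, contrary to the definition of $E$. So the fraction is bounded from below, and \eqref{density} follows in the limit.

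By \eqref{density}, $E_\infty=\mathcal K\times\{0\}$ for a compact set $\mathcal K$. Let $\zeta$ be a test function equal to $1$ near $\mathcal K$. Let $n(r)$ be the cardinality of a maximal $2r$-separated subset of $\mathcal K$. For small $r$, \eqref{density} and \eqref{cap} give
\[
n(r)\,\nu r^{N+2}\le\int_{-r^2}^0\int u_\infty\zeta^2\le C'r^4\int|\nabla\zeta|^2,
\]
with $C'$ independent of $r$ and $\zeta$. Hence $\mathcal H^{N-2}(\mathcal K)$ is at most a constant times the Newtonian capacity of $\mathcal K$. In particular it is finite. Sets of finite $\mathcal H^{N-2}$ measure have zero Newtonian capacity \cite[Section 4.7]{EG}, so in fact $\mathcal H^{N-2}(\mathcal K)=0$. Every open cover of $E_\infty$ covers $E_n$ for large $n$, and the claim follows.

\smallskip
{\it Step 2: covering.} By Step 1, $E=\bigcup_jE^j$, where $E^j$ consists of the $(x,t)\in E$ such that
\[
\mathcal P_\infty^{N-2}\Big(E\cap\big(\overline{B_r(x)}\times[t-r^2/j,\,t+r^2]\big)\Big)<\tfrac12r^{N-2}\quad\text{for }0<r\le1/j.
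\]
Let $U\subset E^j$ have diameter $r\in(0,1/j]$. Choose a point of $U$ whose time is within $r^2/j$ of the infimum of the times in $U$. The corresponding cylinder contains $U$. So $U$ is a countable union of subsets $U_i$ with $\sum({\rm diam}\,U_i)^{N-2}\le r^{N-2}/2$. Iterating, we get $\mathcal P^{N-2}_\infty(U)=0$. Hence $\mathcal P^{N-2}(E)=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{boundary}]
Let $a$ be the essential lower limit of $u$ at $z_0=(x_0,t_0)$. By symmetry, it suffices to exclude $G(a)<g(z_0)$. Suppose that this holds, and choose $\ell^*$ with $G(a)<k^*:=G(\ell^*)<g(z_0)$. We work in a neighborhood of $z_0$ in which $g>k^*$. Set $\hat u=\min\{u,\ell^*\}$ and $\hat F=1_{\{v<k^*\}}F$ in $Q_T$, and $\hat u=\ell^*$, $\hat F=0$ outside $Q_T$. Then $\nabla G(\hat u)\in L^2$.

Identity \eqref{cr} holds for $(\hat u,\hat F)$ whenever $\psi$ vanishes on $[k^*,\infty)$. To see this, extend $u$ by $u_0$ and $F$ by $0$ for $t<0$, and repeat the proof. The test functions used there belong to $L^2_tH^1_0(\Omega)$, and $\psi(v)=0$ for $t<0$. At levels below $k^*$, Lemmas \ref{lemA}--\ref{lemB} and Proposition \ref{positivity} use the equation only through this identity. (In the proof of Lemma \ref{lemA}, Lemma \ref{rank} can be used with $L=\beta(k)$, because $\psi(k)=0$.) So these results apply to $\hat u$.

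The proof of \eqref{past} now gives $\inf_{\Q_r(z_0)}\hat u\to a$ as $r\to0$. If $t_0=0$ this is absurd, since $\hat u=\ell^*$ for $t<0$. If $t_0>0$, rescale $\hat u$ about $z_0$ and normalize it as in the proof of Theorem \ref{main}. We get a sequence with $\inf_{\Q_\e}u_n\to0$ for every $\e$. By {\bf H4}, at all times $u_n\ge\ell^*-a$ on a subset of $B_1$ of measure at least $\delta$. Steps 1 and 2 of the proof of Proposition \ref{blowup}, with $k=(k^*-G(a))/2$, show that the limit nonlinearity satisfies the integral hypothesis of Proposition \ref{positivity}. That proposition then contradicts $\inf_{\Q_\e}u_n\to0$.
\end{proof}

\section{Discontinuity results: proofs}

\begin{proof}[\bf Proof of Theorem \ref{counter}]
We may assume $a=0=G(0)$ and $b>0$. For $0<s\le b$ define
\[
Z(s)=\int_0^s\frac{dG(\ell)}{b-\ell},\qquad R(s)=Z(s)^{-1/(N-2)}.
\]
By \eqref{pair}, $Z$ is continuous and $0<G(s)/b\le Z(s)\le Z(b)<\infty$. So $R$ is nonincreasing, $R(0+)=\infty$, $R(b)>0$, and $R^N=Z^{-p}$ is integrable. Consequently
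\[
\sigma(s)=\frac1{2(N-2)(b-s)}\int_s^bR(\ell)^Nd\ell
\]
extends to a continuous positive function on $[0,b]$. We continue it by constants.

Let $\chi_s$ be the characteristic function of $\{t<0,\ |x|<R(s)\sqrt{-t}\}$, and let
\[
u=\int_0^b\chi_s\,ds,\qquad V=-(-t)_+^{(N-2)/2}\frac x{|x|^N}.
\]
In $\R^{N+1}$ we have $\d_t\chi_s=\Div\big(\frac12R(s)^N(1-\chi_s)V\big)$. Indeed, for $t<0$ both sides equal $-R(s)/(2\sqrt{-t})$ times the surface measure of the sphere $|x|=R(s)\sqrt{-t}$, and $\chi_s(t)\to0$ in $L^1$ as $t\to0$. Integrating in $s$, we get
\[
\d_tu=\Div F,\qquad F=\tfrac12V\int_u^bR(s)^Nds.
\]
Put $\xi=(\sqrt{(-t)_+}/|x|)^{N-2}$, so that $u=f(\xi):=|\{s\in(0,b):Z(s)<\xi\}|$. Since $dG=(b-s)\,dZ$, we have $G(u)=\int_0^\xi(b-f)$. Therefore
\[
\nabla v=(N-2)(b-u)V,\qquad F=\sigma(u)\nabla v.
\]
The same computation gives $F=\nabla[\tilde G(u)]$.

The gradient of $v$ vanishes unless $0<-t\le|x|^2/R(b)^2$. So $\int|\nabla v|^2dt$ is bounded uniformly in $x$, and $u$ is a solution. The function $v$ is continuous away from the origin. Every neighborhood of the origin contains an open set where $u=b$ and an open set where $u=0$. Since $G(b)>0$, the proof is complete.
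\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{iff}]
Theorems \ref{main} and \ref{boundary} show that (i) implies (ii) and (iii). It also implies (iv), because $G$ and $\tilde G$ have the same critical pairs. If (i) fails, translate the solution of Theorem \ref{counter} so that its singular point lies in $Q_T$. This contradicts (ii) and (iv). It also contradicts (iii), with $u_0=u(0)$ and $g=(1-\phi)G(u)$, where $\phi\in C_c^\infty(Q_T)$ equals $1$ near the singular point.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
For $N=3$ and any $d\in(0,1)$, we construct a solution with $\Sigma(u)=\mathcal K\times\{0\}$, where $\mathcal K$ has dimension $d$. Adding $N-3$ dummy variables then gives singular sets of dimension $N-3+d$, which proves the theorem. We write $\simeq$ for two-sided bounds with constants depending on $d$.

\smallskip
{\it Step 1: a radial solution in dimension $n=3-d$.} On $[0,1]$ let
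\[
G(s)=\frac2{4-n}\Big(\frac{s^{(n-2)/4}}{n-2}-\frac{s^{1/2}}2\Big).
\]
This function is strictly increasing, and we extend it to $\R$ so that it remains continuous and strictly increasing. For $y>0$ let $\mathsf u=\min\{1,(-t)_+^2/y^4\}$ and $\mathsf v=G(\mathsf u)$. For $t<0$ and $y^2\ge|t|$,
\[
y^{n-1}\d_y\mathsf v=\frac2{4-n}\big(|t|y^{n-4}-|t|^{(n-2)/2}\big),
\]
which vanishes when $y^2=|t|$. Hence
\begin{equation}\label{radial}
\d_t\mathsf u=y^{1-n}\d_y(y^{n-1}\d_y\mathsf v),\qquad\sup_{y>0}\int|\d_y\mathsf v|^2dt<\infty.
\end{equation}
For $n=3$ these formulas give \eqref{example}.

\smallskip
{\it Step 2: a potential without critical points.} Let $\mathcal K\subset[0,1]$ be the symmetric self-similar Cantor set of dimension $d$, placed on the $x_3$-axis. Its natural measure $\nu$ satisfies $\nu(B_r(x))\simeq r^d$ for $x\in\mathcal K$ and $r\le1$. We work in $B_2$. Write $x=(x',x_3)$, $\delta(x)={\rm dist}(x,\mathcal K)$ and $U(x)=\int|x-\xi|^{-1}d\nu(\xi)$. Since $\int|x-\xi|^{-j}d\nu\simeq\delta^{d-j}$ for $j\ge1$, we have
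\[
U\simeq\delta^{d-1},\qquad|D^jU|\le C_j\delta^{d-1-j},\qquad|\nabla_{x'}U|\simeq|x'|\delta^{d-3}.
\]
On the axis, $D^2U=\lambda\,{\rm diag}(-1,-1,2)$ with $\lambda\simeq\delta^{d-3}$.

Thus $U$ has exactly one critical point $x_I$ in each bounded gap $I$ of $\mathcal K$, and no others. For small $\e>0$, the balls $B_I$ with center $x_I$ and radius $R_I=\e\delta(x_I)$ are disjoint. Outside them, $|\nabla U|\ge c_\e\delta^{d-2}$. On the axis this follows by integrating $\d_3^2U$ from $x_I$, and it is immediate on the two unbounded gaps. The bound on $D^2U$ extends it to $|x'|\le c'_\e\delta$. For larger $|x'|$ it follows from the estimate of $\nabla_{x'}U$.

Outside the balls, let $\tilde U=U$ and $X=\nabla U$. In $B_I$ write $x=x_I+R_Is\omega$, with $|\omega|=1$ and $0<s<1$. Let $\Pi$ be the orthogonal projection onto $\R\omega$, and set
\[
\tilde U(x)=U(x_I+R_Is^{1/2}\omega),\qquad X(x)=s^{-2/3}\big(\Pi+\tfrac23\Pi^\perp\big)\nabla U(x_I+R_Is^{2/3}\omega).
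\]
In $B_I$ the field $X$ is the Piola transform of $\nabla U$ under $s\mapsto s^{2/3}$. It is bounded there, and it has the same normal component as $\nabla U$ on $\d B_I$. So $\Div X=0$ in $B_2\setminus\mathcal K$. With $M=R_ID^2U(x_I)$, Taylor's formula gives, in $B_I$,
\[
\nabla\tilde U=\big(\tfrac12\Pi+\Pi^\perp\big)M\omega+O(\e|M|),\qquad X=\big(\Pi+\tfrac23\Pi^\perp\big)M\omega+O(\e|M|).
\]
Moreover, $|M\omega|\simeq|M|\simeq\e\delta^{d-2}$. Fixing $\e$ small, we obtain a.e.\ in $B_2$
\[
\tilde U\simeq\delta^{2-n},\qquad|X|^2\simeq|\nabla\tilde U|^2\simeq X\cdot\nabla\tilde U\simeq\delta^{2-2n}.
\]

\smallskip
{\it Step 3: conclusion.} Let $y(x)=\tilde U(x)^{-1/(n-2)}$, so that $y\simeq\delta$ and $|\nabla y|\simeq1$. Define
\[
u=\mathsf u(y(x),t),\qquad\rho=-y^{n-1}X\cdot\nabla y,\qquad F=-y^{n-1}\d_y\mathsf v\;X.
\]
Then $\rho\simeq1$ and $|F|^2\simeq|\nabla v|^2\simeq F\cdot\nabla v$. For $t<0$ we have $u=1$ and $F=0$ near $\mathcal K$. So \eqref{radial} and $\Div X=0$ give $\rho\,\d_tu=\Div F$ for $t<0$. By \eqref{radial}, $\nabla v\in L^2$. Since $u(t)\to0$ in $L^1$ as $t\to0$, the function $u$ is a solution in $B_2\times\R$. It is continuous outside $\mathcal K\times\{0\}$, and at each point of that set $u_*=0$ and $u^*=1$.
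\end{proof}

\end{document}
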